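# CURVES OF GENUS AT LEAST 2 DOMINATED BY SHIMURA CURVES

Claude

*Autonomous unpublished manuscript*

ABSTRACT. We consider Shimura curves over totally real fields $F$ whose level and discriminant are prime to a place of $F$ with completion $\mathbb Q_2$. We prove that, with finitely many exceptions, every $F$-morphism from such a curve onto a curve of genus at least two is the quotient map by a Fuchsian group. The exceptions are finite in number for all fields, quaternion algebras, levels and genera taken together. In particular, these Shimura curves dominate over $F$ only finitely many curves of each genus $g\ge2$, up to isomorphism over $\mathbb C$.

## 1. INTRODUCTION

Let $C$ be a curve of genus $g\ge 2$ over a totally real field $F$. A Shimura curve may dominate $C$ for an obvious reason: $C$ may be the quotient of the upper half plane by a larger arithmetic group. Other morphisms also occur, and we call them exceptional. On modular curves they can be studied through $q$-expansions. The remaining Shimura curves have no cusps, and that method is unavailable.

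We show that the exceptional morphisms are finite in number, under a local hypothesis at 2. Earlier results mostly concern modular curves. In [GG03] the 149 new modular curves of genus 2 with $\mathbb Q$-simple jacobian are found. In [BGGP05] it is conjectured that the curves $X_1(N)$ dominate only finitely many curves over $\mathbb Q$ of each genus $g\ge2$. This is proved there for new curves, and for levels that are smooth or have widely spaced divisors. In [DO25] it is shown that $X_0(p)$ has no exceptional morphism over $\mathbb Q$ for primes $p<3000$. The finiteness of the Shimura curves that themselves have bounded genus or gonality is treated in [LMR06] and [Qiu23]. For $F\ne\mathbb Q$ we know of no earlier finiteness theorem for the curves dominated by Shimura curves whose levels involve infinitely many primes.

In section 2 we define exceptional parametrizations and state the main theorem. It applies to all totally real fields that embed in $\mathbb Q_2$. These include $\mathbb Q$, the fields $\mathbb Q(\sqrt d)$ with $d\equiv1 \pmod 8$, and infinitely many fields of each degree greater than one. Newness is not assumed, and neither the degree of $F$ nor the genus is bounded.

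In section 3 we recall the lifting of Frobenius given by the congruence relation. In section 4 we show that its iterates separate the points of a fibre. This bounds the genus in the exceptional case, over any $F$, in terms of a single good prime. In section 5 we compare the liftings attached to the points of a fibre, and in section 6 we bound the size of the fibre and finish the proof. As a consequence we obtain the conjecture of [BGGP05] for all odd levels. Levels divisible by every suitable prime above 2 are not covered. Section 7 exhibits an exceptional parametrization.

The comparison of Hecke divisors in section 4 goes back to the study of automorphisms of modular curves by Ogg and by Kenku and Momose [KM88]. The differential of a congruence relation, its link with the Schwarzian equation, and the uniqueness of liftings are ideas of Ihara [Iha74], [Iha82], which we adapt in sections 4 and 6. The new ingredient is Proposition 5.3: the Hecke relation in the jacobian of $C$ forces the lifting of Frobenius modulo 4 to have degree at most 8 over $C$.

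## 2. Exceptional parametrizations

Let $F\subset\mathbb R$ be a totally real number field. Let $B$ be a quaternion algebra over $F$, split at the given real place and ramified at the others. Write $\widehat B^\times$ for the group of finite adelic points of $B^\times$, and $\mathfrak H$ for the upper half plane.

For a compact open subgroup $U\subset\widehat B^\times$, let $X_U$ be the canonical model over $F$ of the compactification of $B^\times\backslash\big((\mathbb C\smallsetminus\mathbb R)\times\widehat B^\times/U\big)$. It is smooth, projective and connected, but need not be geometrically connected. The group $\widehat B^\times$ acts on the tower of these curves by $F$-automorphisms.

**Definition 2.1.** *A prime $\mathfrak p$ of $F$ is good for $(B,U)$ if $B_{\mathfrak p}\simeq M_2(F_{\mathfrak p})$ and $U=GL_2(\mathcal O_{\mathfrak p})\times U^{\mathfrak p}$. A parametrization is a nonconstant $F$-morphism $\pi:X_U\to C$, where $C$ is a smooth, projective, geometrically connected curve of genus $g\ge2$.*

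On a geometric component $\Gamma\backslash\mathfrak H^*$ of $X_U$, a parametrization gives a holomorphic map $\tilde\pi:\mathfrak H\to C(\mathbb C)$. Put
$$\Gamma_\pi=\{\gamma\in PSL_2(\mathbb R):\tilde\pi\circ\gamma=\tilde\pi\}.$$
This group is discrete, because the fibres of $\tilde\pi$ are. It therefore contains $\Gamma$ with finite index, and lies in the commensurator $B_+^\times/F^\times$.

**Definition 2.2.** *The reduced degree $\delta$ of $\pi$ is the degree of $\Gamma_\pi\backslash\mathfrak H^*\to C_{\mathbb C}$. We call $\pi$ exceptional if $\delta>1$.*

**Proposition 2.1.** *The stabilizer $K$ of $\pi$ in $\widehat B^\times$ contains $F^\times U$ with finite index. The geometric components of the quotient $X$ of the tower by $K$ are the curves $\Gamma_\pi\backslash\mathfrak H^*$.*

*Proof.* Distinct cosets of $F^\times U$ in $K$ give distinct $C$-morphisms from the tower to $X_U$, and there are at most $\deg\pi$ of these.

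The component of $X$ indexed by $b\in\widehat B^\times$ is the quotient of $\mathfrak H^*$ by $B_+^\times\cap bKb^{-1}$, and this group fixes $\tilde\pi$. Conversely, let $\gamma\in B_+^\times$ fix $\tilde\pi$, and put $k=b^{-1}\gamma b$. Then $\pi$ and $\pi\circ k$ agree on a geometric component of a curve in the tower. That curve is connected over $F$, so they agree everywhere and $k\in K$. □

From now on $\pi$ also denotes the induced morphism $X\to C$. The geometric components of $X$ are Galois conjugate, so $\delta$ does not depend on the component.

For a lattice $\Gamma$, let $\nu(\Gamma)$ be the number of elliptic points and cusps of $\Gamma\backslash\mathfrak H^*$. Let $-2\mu(\Gamma)$ be the orbifold Euler characteristic of $\Gamma\backslash\mathfrak H$. Then $\mu$ is proportional to the area, and
$$\operatorname{genus}(\Gamma\backslash\mathfrak H^*)-1+\nu(\Gamma)/4\le\mu(\Gamma).\tag{1}$$
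We write $\operatorname{gon}C$ for the gonality over $\mathbb C$.

**Lemma 2.2.** *We have $\delta(g-1)\le\mu(\Gamma_\pi)\le\frac{32}{3}\,\delta\operatorname{gon}C$.*

*Proof.* The first inequality follows from (1) and the Hurwitz formula. A map of degree $d$ from $\Gamma\backslash\mathfrak H^*$ to $\mathbb P^1$ gives $\lambda_1\mu(\Gamma)\le2d$, by the Li–Yau inequality (see [Abr96]). For congruence groups $\lambda_1\ge3/16$ (see [LMR06]). □

**Theorem 2.3.** *Let $(F,B,U)$ range over all triples having a good prime $\mathfrak p$ with $F_{\mathfrak p}=\mathbb Q_2$, and let $\pi$ range over their exceptional parametrizations. Then the groups $\Gamma_\pi$ fall into finitely many conjugacy classes, and the maps $\Gamma_\pi\backslash\mathfrak H^*\to C_{\mathbb C}$ fall into finitely many isomorphism classes.*

The proof has four stages.

1. **Reducing.** The Hecke correspondence at $\mathfrak p$ gives a lifting $\Phi$ of Frobenius on $X$, and a linear relation in the jacobian $J(C)$.
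2. **Separating.** Distinct points of a fibre of $\pi$ induce distinct liftings of Frobenius on $C$.
3. **Linearizing.** These liftings take at most 8 values modulo 4. The difference of any two that agree modulo 4 has a fixed leading term.
4. **Counting.** If there are few elliptic points and cusps, that leading term is a regular section of a line bundle of negative degree.

## 3. Reducing

In this section and the next, $\mathfrak p$ is any good prime. Let $\mathcal O=\mathcal O_{\mathfrak p}$, with uniformizer $\varpi$ and residue field $\mathbb F_q$. A bar denotes reduction, and $\mathrm{Fr}$ is the $q$-power Frobenius.

The projection of $K$ to $B_{\mathfrak p}^\times$ is compact modulo the centre and contains $GL_2(\mathcal O)$, so it lies in $F_{\mathfrak p}^\times GL_2(\mathcal O)$. Hence $K$ is generated by $F^\times$, $GL_2(\mathcal O)$ and elements with trivial component at $\mathfrak p$. Choose $U'\subset U$ open and normal in $K$, with $\mathfrak p$ good and $U'^{\mathfrak p}$ sufficiently small. Put $X'=X_{U'}$ and $G=K/F^\times U'$, so that $X=X'/G$.

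We use the following standard facts ([DR73], [Buz97], [Car86], [Jar99]). Here $T$ is the Hecke correspondence at $\mathfrak p$, or its transpose, according to conventions.

(a) The curve $X'$ has a smooth projective model $\mathcal X'$ over $\mathcal O$, on which $G$ and the centre of $\widehat B^\times$ act. The correspondence $T$ is the image of a curve $X'_0(\mathfrak p)$ whose two projections to $X'$ have degree $q+1$ and are étale away from the cusps.

(b) There is a central element $S$ such that $(z,z')\in T$ if and only if $(z',Sz)\in T$. The closure of $T$ in $\mathcal X'\times\mathcal X'$ has special fibre $\Pi+\Pi'$, where
$$\Pi=\{(z,\mathrm{Fr}\,z)\},\qquad \Pi'=\{(\mathrm{Fr}\,z,Sz)\}.$$

(c) The curve $X'_0(\mathfrak p)$ has a regular model, finite and flat over $\mathcal X'$ by either projection. Its special fibre consists of two curves, mapping isomorphically onto $\Pi$ and $\Pi'$ and crossing transversally at the supersingular points.

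The quotient $\mathcal X=\mathcal X'/G$ is smooth over $\mathcal O$ ([KM85], notes on chapters 8 and 10). No nontrivial element of $G$ acts trivially on a component of $\overline X'$, since the automorphism scheme of a curve of genus at least 2 is unramified. By purity, $\mathcal X'\to\mathcal X$ is étale outside the closure of the elliptic points and cusps. The correspondence $T$ descends to a relative divisor on $\mathcal X\times\mathcal X$, which again satisfies (b).

A curve of genus at least 2 dominated by a curve with good reduction has good reduction, and the morphism extends to the smooth models ([LL99], §4). Applying this over the maximal unramified extension and descending, we obtain a smooth model $\mathcal C$ of $C$ and a finite morphism $\pi:\mathcal X\to\mathcal C$.

**Proposition 3.1.** *Every central element of $\widehat B^\times$ covers an automorphism of $C$; in particular, $\pi S=\sigma\pi$ for some $\sigma\in\operatorname{Aut}C$. Moreover, $\pi_*T=t\,\pi_*$ for some $t\in\operatorname{End}_F(J(C))\otimes\mathbb Q$.*

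*Proof.* The jacobian of $X_U$ is $F$-isogenous to a product of powers of simple, pairwise nonisogenous abelian varieties, attached to Galois orbits of automorphic representations. On each power, $T$ and the centre act by scalars in the Hecke field ([YZZ13], §3.2). They therefore preserve every abelian subvariety defined over $F$.

This gives $t$, and shows that the centre preserves $\pi^*H^0(C,\Omega^1)$. The field $F(C)$ is generated by the functions $\omega_1/\omega_2$ and $d(\omega_1/\omega_2)/\omega_2$, with $\omega_i\in H^0(C,\Omega^1)$ (cf. [BGGP05], Proposition 2.11). So the centre preserves this field. □

The first projection of $T$ is étale along $\Pi\smallsetminus\Pi'$. Hence, on the formal completion of $\mathcal X$ with finitely many closed points removed, one branch of $T$ is the graph of a lifting $\Phi$ of $\mathrm{Fr}$. It is finite and flat of degree $q$, and commutes with $S$. By (b), the other branch is $\{(\Phi z,Sz)\}$.

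We call a point of $X$ or $C$, with values in a complete valued extension of $F_{\mathfrak p}$, *generic* if it reduces to a generic point of the special fibre. For generic $z$ we have the equality of divisors
$$T(\Phi z)=\Phi^2z+S\,\Phi^{-1}(\Phi z).\tag{2}$$

## 4. Separating

**Proposition 4.1.** *Let $z,z'$ be generic points on the same geometric component of $X$. If $\pi\Phi^jz=\pi\Phi^jz'$ for all $j\ge0$, then $z=z'$.*

*Proof.* Let $Y$ be the normalization of $X\times_CX$. On $Y_{\mathbb C}$ let $\tau_1,\tau_2$ be local lifts to $\mathfrak H$ of the two projections. The Schwarzian derivative
$$Q=\{\tau_2,\tau_1\}\,d\tau_1^2$$
is a well-defined meromorphic quadratic differential. Its poles lie above elliptic points, cusps and ramification points of $\pi$, all of which are algebraic. So $Q=\sum c_iQ_i$, with $Q_i$ defined over $F$ and $c_i\in\mathbb C$ linearly independent over $F$.

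Put $P_j=(\Phi^jz,\Phi^jz')\in Y$. The pair $(P_j,P_{j+1})$ is the generic point of an $F$-curve in $Y\times Y$ along which both coordinates are related by $T$. Since $T$ is locally given by Möbius transformations, the two pullbacks of $Q$ to this curve agree. So do those of each $Q_i$.

Let $y$ be an étale coordinate on $\mathcal X$ at the generic points of $\overline X$. Using the first projection, write $Q_i=f\,dy^2$. As $\Phi$ lifts Frobenius, $d(\Phi^*y)/dy$ is divisible by $\varpi$. Thus
$$|f(P_j)|\le|\varpi|^2\,|f(P_{j+1})|.$$
Each $P_j$ defines an absolute value on the function field of a component of $Y_{F_{\mathfrak p}}$, extending the one defined by $\overline C$. There are finitely many such extensions, so $|f(P_j)|$ is bounded. Hence $f(P_0)=0$, and $Q$ vanishes on the $F$-component $Y_0$ of $Y$ through $P_0$.

A local branch of $Y_0(\mathbb C)$ therefore lifts to some $\gamma\in PSL_2(\mathbb C)$ with $\tilde\pi\gamma=\tilde\pi$ on an open set. The identity then holds on the connected set $\mathfrak H\cap\gamma^{-1}\mathfrak H$. The map $\tilde\pi$ cannot be continued across any boundary point of $\mathfrak H$, because its fibres accumulate there. So $\gamma\mathfrak H=\mathfrak H$, and $\gamma\in\Gamma_\pi$. By Proposition 2.1, $Y_0$ is the diagonal. □

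**Theorem 4.2.** *Let $F$ be any totally real field. If $\pi$ is exceptional and there is a good prime of norm $q$, then $\operatorname{gon}C\le2q+2$ and $g\le1+64(q+1)/3$.*

*Proof.* Choose distinct generic points $z,z'$ on one geometric component, with the same image. By Proposition 4.1, after applying a power of $\Phi$ we may assume that $\pi z=\pi z'=x$ and $\pi\Phi z\ne\pi\Phi z'$.

The point $\pi\Phi z$ is the only point of $\pi_*Tz$ that reduces to $\mathrm{Fr}\,\bar x$, since the others reduce to $\sigma\mathrm{Fr}^{-1}\bar x$. Therefore the divisor
$$D=\pi_*Tz-\pi_*Tz'=\sum n_PP$$
is nonzero.

Let $\partial$ be a nonzero $F$-derivation of the algebraic closure of $F(x)$. It gives a nonzero tangent vector $\partial P$ at each point of $D$. By Proposition 3.1, every regular differential $\omega$ satisfies
$$\sum n_P\,\omega(\partial P)=(t^*\omega)(\partial x)-(t^*\omega)(\partial x)=0.$$
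So the support of $D$, which has at most $2q+2$ points, imposes dependent conditions on the canonical system. By Riemann–Roch it moves in a pencil. The bound on $g$ follows from Lemma 2.2. □

## 5. Linearizing

From now on $F_{\mathfrak p}=\mathbb Q_2$. For an étale coordinate $y$ on $\mathcal X$, write $\partial=d/dy$ and $\Phi^*y=y^2+2h$. Put
$$u_y=\tfrac12\,\partial(\Phi^*y)=y+\partial h\pmod 2.$$
The form $dy/u_y$ does not depend on $y$; it is Ihara's differential. Since $\partial^2=0$ in characteristic 2,
$$\partial u_y=1.\tag{3}$$
In particular $u_y\neq0$.

Let $\xi$ be an étale coordinate on $\mathcal C$ at the generic point of $\overline C$. Let $L$ be the Lie algebra of the jacobian of $\mathcal C$. Write the differential of the Abel–Jacobi map as $\alpha\,d\xi$, where $\alpha$ takes values in $L$, and put $\alpha'=d\alpha/d\xi$. Finally, put $t_0=\sigma^{-1}t$.

**Lemma 5.1.** *The operator $t_0$ preserves $L$. At the generic point $\bar x$ of $\overline C$, the vectors $\alpha(\bar x)$ and $\alpha'(\bar x)$ are linearly independent, and $t_0\,\alpha(\mathrm{Fr}\,\bar x)=\alpha'(\bar x)$.*

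*Proof.* By (b), $t_0$ reduces to the endomorphism $\sigma^{-1}\mathrm{Fr}+V$ of $J(\overline C)$, where $V$ is the Verschiebung. Hence $t_0$ preserves
$$H^1_{\rm cris}(\overline C/\mathbb Z_2)=H^1_{\rm dR}(\mathcal C/\mathbb Z_2),$$
and so also the saturated submodule $H^0(\mathcal C,\Omega^1)$. Modulo 2 it acts on this submodule as $V$ does, that is, by the Cartier operator $f\,d\xi\mapsto\sqrt{f'}\,d\xi$. Since $\sqrt{f'}(\mathrm{Fr}\,\bar x)=f'(\bar x)$, the formula follows. The independence holds because the canonical map of $\overline C$ is separable. □

Let $z$ be a generic point with values in a complete discrete valuation ring with uniformizer 2. Since $\Phi$ has degree 2, we have $\Phi^{-1}(\Phi z)=z+z^*$. The point $z^*$ has values in the same ring, and $z^*\equiv z\pmod2$. Put
$$x=\pi z,\qquad x^*=\pi z^*,\qquad x_j=\pi\Phi^jz.$$
Then (2) gives
$$\sigma^{-1}\pi_*T(\Phi z)=\sigma^{-1}x_2+x+x^*.\tag{4}$$

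**Lemma 5.2.** *The morphism $\bar\pi:\overline X\to\overline C$ is separable on every component.*

*Proof.* Let $z$ be the tautological point over the completed local ring of $\mathcal X$ at a generic point of $\overline X$. By (4) and Proposition 3.1,
$$\sigma^{-1}\alpha(x_2)\,d\xi(x_2)+\alpha(x)\,d\xi(x)+\alpha(x^*)\,d\xi(x^*)=t_0\alpha(x_1)\,d\xi(x_1).$$
Let $k$ be the valuation of $d\xi(x)/dy$. Since $u_y\ne0$, the form $d\xi(x_j)$ has valuation $k+j$. The form $d\xi(x^*)$ has valuation at least $k$.

Suppose that $k\ge1$. Then Taylor's formula gives $x^*\equiv x\pmod 4$. Take the exterior product of the displayed identity with $\alpha(x)$. The left side becomes divisible by $2^{k+2}$, while the right side has valuation $k+1$ by Lemma 5.1. So $k=0$. □

Let $R$ be the completed strict henselization of $\mathcal C$ at the generic point of $\overline C$. Its residue field $\kappa$ is a separable closure of $\mathbb F_2(\overline C)$. Now let $x\in\mathcal C(R)$ be the tautological point. By Lemma 5.2, the fibre $Z=\pi^{-1}(x)$ lies in $\mathcal X(R)$. It has $\delta$ points on each geometric component.

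Each $z\in Z$ identifies $R$ with a completed strict henselization of $\mathcal X$. Thus $\Phi$ induces a unique endomorphism $\varphi_z$ of $R$ that lifts the squaring map of $\kappa$ and satisfies $\varphi_z(z)=\Phi z$. We have $\pi\Phi^jz=\varphi_z^j(x)$.

Let $z\ne z'$ be points of $Z$ on the same geometric component. By Proposition 4.1, $\varphi_z\ne\varphi_{z'}$. Let $n=n(z,z')\ge1$ be the largest integer such that $\varphi_z\equiv\varphi_{z'}\pmod{2^n}$. The map $(\varphi_z-\varphi_{z'})/2^n$ induces a derivation of $\kappa$ relative to the squaring map. So there is $s=s(z,z')\in\kappa^\times$ with
$$\varphi_zf-\varphi_{z'}f\equiv2^ns\,(df/d\xi)^2\pmod{2^{n+1}}\qquad(f\in R).\tag{5}$$

**Proposition 5.3.** (1) *As $z$ runs over the points of $Z$ on one geometric component, $\varphi_z\xi$ takes at most 8 values modulo 4.*

(2) *There is $\lambda\in\mathbb F_2(\overline C)$ such that $s(z,z')=\lambda$ for all pairs with $n(z,z')\ge2$.*

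*Proof.* Let $a,b\in\mathcal C(R)$ be generic points with the same reduction $\bar a$, and write $\xi(a)-\xi(b)=2^mr$ with $m\ge1$. The logarithm of the class $[a-b]$ in the formal group of the jacobian is $\int_b^a\alpha\,d\xi$. Integrating the Taylor series gives
$$\log[a-b]\equiv\begin{cases}2\,\big(r\,\alpha(\bar a)+r^2\alpha'(\bar a)\big)\pmod 4&\text{if }m=1,\\ 2^m\,r\,\alpha(\bar a)\pmod{2^{m+1}}&\text{if }m\ge2.\end{cases}\tag{6}$$

Let $x'_j$ and $x'^*$ be the points attached to $z'$. Apply $\pi_*T=t\pi_*$ to the class of $\Phi z-\Phi z'$. By (4),
$$\sigma^{-1}\log[x_2-x_2']+\log[x^*-x'^*]=t_0\log[x_1-x_1'].\tag{7}$$
By (5), $\xi(x_1)-\xi(x_1')\equiv2^ns$ modulo $2^{n+1}$. Since $\varphi_{z'}\xi\equiv\xi^2\pmod2$, it also gives
$$\xi(x_2)-\xi(x_2')=\varphi_z(\varphi_z\xi-\varphi_{z'}\xi)+(\varphi_z-\varphi_{z'})(\varphi_{z'}\xi)\equiv2^ns^2\pmod{2^{n+1}}.$$

Suppose that $n=1$. By (6), (7) and Lemma 5.1, there is $r\in\kappa$ with
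$$\sigma^{-1}\big(s^2\alpha(\mathrm{Fr}^2\bar x)+s^4\alpha'(\mathrm{Fr}^2\bar x)\big)+r\,\alpha(\bar x)+r^2\alpha'(\bar x)=s\,\alpha'(\bar x)+s^2t_0\alpha'(\mathrm{Fr}\,\bar x).$$
Apply two linear forms dual to $\alpha(\bar x)$ and $\alpha'(\bar x)$. We obtain
$$r=A_1(s^2),\qquad r^2=s+A_2(s^2),$$
where $A_1,A_2$ are polynomials of degree at most 2, without constant term and independent of $z,z'$. So $s$ is a root of $s+A_2(s^2)+A_1(s^2)^2$. This polynomial is nonzero, has degree at most 8, and vanishes at 0. Fixing $z$ and varying $z'$ proves (1).

Suppose that $n\ge2$. By (7), $\log[x^*-x'^*]$ is divisible by $2^n$. By (6) and the independence of $\alpha(\bar x)$ and $\alpha'(\bar x)$, it follows that $x^*\equiv x'^*\pmod{2^n}$. Then (7) becomes
$$s^2\sigma^{-1}\alpha(\mathrm{Fr}^2\bar x)+r\,\alpha(\bar x)=s\,\alpha'(\bar x)$$
for some $r\in\kappa$. Taking the exterior product with $\alpha(\bar x)$ and dividing by $s$, we get
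$$s\cdot\sigma^{-1}\alpha(\mathrm{Fr}^2\bar x)\wedge\alpha(\bar x)=\alpha'(\bar x)\wedge\alpha(\bar x)\ne0.$$
This determines $s$ and shows that it lies in $\mathbb F_2(\overline C)$. □

## 6. Counting

Call a point of $\overline X$ *special* if it is the reduction of an elliptic point or a cusp. Each geometric component has at most $\nu=\nu(\Gamma_\pi)$ special points.

**Lemma 6.1.** *Let $y$ be an étale coordinate at a point $P$ that is not special. Then either $u_y$ has a double pole at $P$, or $\Phi$ extends across $P$ and $u_y$ is a unit there.*

*Proof.* As $\mathcal X'\to\mathcal X$ is étale above $P$, we may work on $\mathcal X'$.

If $P$ is not supersingular, $\Phi$ extends across $P$ by (c). By (a), $\partial(\Phi^*y)$ has no horizontal zero through $P$. So it is a unit times a power of 2, and the exponent is 1 because $u_y\ne0$.

If $P$ is supersingular, the model in (c) maps isomorphically onto the germ of $T$ at $(P,\mathrm{Fr}\,P)$, because $\Pi$ and $\Pi'$ have distinct tangents. So $T$ is regular there. Write its equation as
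$$(y_2-y_1^2)\,G_1+2G_2=0,$$
where $y_1,y_2$ are the two copies of $y$ and $G_1$ lifts an equation of $\Pi'$. Regularity forces $G_2$ to be a unit. Hence $h\equiv(G_2/G_1)|_\Pi$ has a simple pole, and $u_y$ has a double pole. □

Assume that $\delta>8$. Let $n$ be the maximum of the numbers $n(z,z')$. By Proposition 5.3(1), $n\ge2$.

Each $z\in Z$ has at most one partner $z'$ with $n(z,z')=n$. Indeed, two partners $z'\ne z''$ would satisfy $n(z',z'')>n$, by Proposition 5.3(2). The partner relation is Galois equivariant. So the points having a partner form the fibre of a union $\mathcal X_1$ of connected components of $\mathcal X$. Exchanging partners defines an involution $w$ of the completion of $\mathcal X_1$ at the generic points of $\overline X_1$, with
$$\pi w=\pi,\qquad w\Phi w\equiv\Phi\pmod{2^n}.$$
Two distinct points on one geometric component are partners exactly when $\pi z=\pi z'$ and $\pi\Phi z\equiv\pi\Phi z'\pmod{2^n}$. These conditions are invariant under $S$. Hence $S$ preserves $\mathcal X_1$ and commutes with $w$.

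For a function $f$ on this completion, put
$$s_f=2^{-n}\big((w\Phi w)^*f-\Phi^*f\big)\pmod2.$$
Then $s_f=(\partial f)^2s_y$, and $s_\xi=\lambda\ne0$. The reduction $\bar w$ extends to an automorphism of $\overline X_1$.

**Lemma 6.2.** *Let $P$ be a closed point of $\overline X_1$. Let $y$ and $\xi_P$ be étale coordinates at $P$ and $\pi(P)$. Then*
$$s_y=\rho_P+\eta_P^2,$$
*where $\rho_P$ has at most a simple pole at $P$ and $\eta_P\,\partial\xi_P$ is regular at $P$. If $\Phi$ extends across both $P$ and $\bar wP$, then $\rho_P$ is regular at $P$.*

*Proof.* We show by induction that $w$ extends to an automorphism of $\mathcal X_1\otimes\mathbb Z/2^j$ for $1\le j\le n$. This holds for $j=1$. Assume it for some $j\le n$.

Modulo $2^j$, the involution $w$ commutes with $\Phi$ and $S$, so $w\times w$ preserves $T$ at the generic points of $\Pi$ and $\Pi'$. A relative Cartier divisor on a smooth $\mathbb Z/2^j$-scheme has no embedded points. Therefore $w\times w$ preserves $T$ modulo $2^j$.

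By smoothness, $w\bmod 2^j$ lifts to an isomorphism $v$ from a formal affine neighbourhood of $P$ onto one of $\bar wP$. The divisors $T$ and $(v\times v)^{-1}T$ then have local equations $H$ and $H+2^jH_1$. Their branches along $\Pi$ are the graphs of $\Phi$ and $v^{-1}\Phi v$. Thus
$$\rho:=2^{-j}\big((v^{-1}\Phi v)^*y-\Phi^*y\big)\equiv\frac{H_1}{\partial H/\partial y_2}\Big|_\Pi\pmod 2.$$
This has at most a simple pole at $P$, since $\Pi$ and $\Pi'$ are transversal. It is regular if $\Phi$ extends across $P$ and $\bar wP$.

Write $w=v\varepsilon$, with $\varepsilon^*y=y+2^j\eta$. Any lifting $\Psi$ of Frobenius has zero differential modulo 2, so
$$(\varepsilon^{-1}\Psi\varepsilon)^*y\equiv\Psi^*y+2^j\eta^2\pmod{2^{j+1}}.$$
Taking $\Psi=v^{-1}\Phi v$ gives
$$2^{n-j}s_y\equiv\rho+\eta^2\pmod 2.$$

If $j<n$, the square $\eta^2$ has at most a simple pole modulo 2. So $\eta$ is regular at $P$, and $w$ extends across $P$ modulo $2^{j+1}$. This completes the induction.

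For $j=n$ we obtain the decomposition, with $\rho_P=\rho$ and $\eta_P=\eta$. Finally, $\pi v\varepsilon=\pi$ gives
$$\eta\,\partial\xi_P\equiv2^{-n}\big(\pi^*\xi_P-(\pi v)^*\xi_P\big)\pmod2,$$
and the right side is regular at $P$. □

**Proposition 6.3.** *We have $\delta\le\max(8,\,48\,\nu)$.*

*Proof.* Suppose that $\delta>8$ and $\delta>48\nu$. Fix a geometric component $\overline X{}^\circ$ of $\overline X_1$. It is preserved by $\bar w$. Under a change of coordinate, $\partial s_y$ and $u_y$ are multiplied by the same factor. Hence
$$\psi=\partial s_y/u_y$$
is a well-defined rational function on $\overline X{}^\circ$.

We first bound its poles. By Lemma 6.2, $\partial s_y=\partial\rho_P$ has at most a double pole at $P$. By (3), $u_y$ has at most a simple zero. So every pole of $\psi$ has order at most 3.

Suppose that neither $P$ nor $\bar wP$ is special. The form $dy/u_y$ is invariant under $\bar w$, because $n\ge2$. So the same alternative of Lemma 6.1 holds at both points. In the first case $u_y$ has a double pole. In the second, $u_y$ is a unit and $\rho_P$ is regular. Either way $\psi$ is regular at $P$. Thus $\psi$ has at most $2\nu$ poles, and
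$$\deg\psi\le6\nu.$$

On the other hand, the choice $y=\xi$ gives $\psi=(d\lambda/d\xi)/u_\xi$. Here $\lambda$ is a function on $\overline C$, and $u_\xi$ is determined by $\Phi^*\xi$ modulo 4. By Proposition 5.3(1), $\psi$ lies in an extension of $\overline{\mathbb F}_2(\overline C)$ of degree at most 8. If $\psi$ were nonconstant, its degree on $\overline X{}^\circ$ would be at least $\delta/8>6\nu$. So $\psi$ is constant.

Applying $\partial$ to $\partial s_y=\psi u_y$ and using (3), we get $\psi=0$. Then every $\rho_P$ has zero derivative, so it is a square. Having at most a simple pole, it is regular at $P$. Consequently
$$(d\xi_P/d\xi)^2\lambda=s_{\xi_P}=(\partial\xi_P)^2\rho_P+(\eta_P\,\partial\xi_P)^2$$
is regular at every $P$. So $\lambda\,(d\xi)^{-2}$ is a nonzero regular section of $(\Omega^1_{\overline C})^{\otimes-2}$. This is impossible, since $g\ge2$. □

*Proof of Theorem 2.3.* Let $\pi$ be exceptional. By Theorem 4.2, $\operatorname{gon}C\le6$ and $g\le65$. Lemma 2.2 and Proposition 6.3 give
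$$\mu(\Gamma_\pi)\le64\,\delta\le\max\big(512,\ 3072\,\nu(\Gamma_\pi)\big).\tag{8}$$

Let $\widetilde K$ be the product of $K$ and the centre of $\widehat B^\times$. By Proposition 3.1, $\widetilde K/K$ embeds in $\operatorname{Aut}C$, whose order is at most $84\cdot64$. So $\Gamma_\pi$ has bounded index in a congruence subgroup $\widetilde\Gamma$ of the adjoint group $B_+^\times/F^\times$. Moreover,
$$\nu(\Gamma_\pi)/\mu(\Gamma_\pi)\le\nu(\widetilde\Gamma)/\mu(\widetilde\Gamma).$$

Frączyk and Raimbault [FR19] prove that
$$\operatorname{genus}(\widetilde\Gamma\backslash\mathfrak H^*)/\mu(\widetilde\Gamma)\longrightarrow1$$
along any sequence of pairwise nonconjugate congruence lattices in $PSL_2(\mathbb R)$, with $F$ and $B$ allowed to vary. By (1), $\nu(\widetilde\Gamma)/\mu(\widetilde\Gamma)\to0$ as $\mu(\widetilde\Gamma)\to\infty$. Together with (8), this bounds $\mu(\Gamma_\pi)$ by an absolute constant.

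Arithmetic Fuchsian groups of bounded coarea form finitely many conjugacy classes [Bor81]. By the theorem of de Franchis and Severi, each of the corresponding curves has finitely many maps onto curves of genus at least 2. □

**Corollary 6.4.** *Fix $g\ge2$.*

(1) *Up to isomorphism over $\mathbb C$, only finitely many curves of genus $g$ have a parametrization with a good prime $\mathfrak p$ such that $F_{\mathfrak p}=\mathbb Q_2$. Here $F$, $B$ and $U$ all vary.*

(2) *Up to isomorphism over $\mathbb Q$, only finitely many curves of genus $g$ are dominated over $\mathbb Q$ by some $X_1(N)$ with $N$ odd.*

*Proof.* If $\delta=1$, Lemma 2.2 bounds $\mu(\Gamma_\pi)$ in terms of $g$. With Theorem 2.3, this shows that the groups $\Gamma_\pi$ lie in finitely many conjugacy classes, and (1) follows.

In (2), these groups are commensurable with $PSL_2(\mathbb Z)$, so conjugacy between them is realized in $GL_2^+(\mathbb Q)$. Hence, for every prime $p$ outside a finite set depending only on $g$, the group $K$ contains a conjugate of $SL_2(\mathbb Z_p)$. It also contains elements of $GL_2(\mathbb Q_p)$ with every determinant in $\mathbb Z_p^\times$, because the level group of $X_1(N)$ does. Being compact modulo the centre, $K$ then contains a conjugate of $GL_2(\mathbb Z_p)$. By section 3, $C$ has good reduction at $p$. By Hermite's theorem, each curve in (1) has only finitely many models over $\mathbb Q$ with good reduction outside a fixed finite set. □

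**Remark 6.1.** *The hypothesis on $\mathfrak p$ matters in two places. For a residue field with $q$ elements, (7) would contain $q-1$ unknown points in place of $x^*$, against only $g$ equations. If $\mathfrak p$ has norm 2 but is ramified, (3) fails. Without the hypothesis we obtain only Theorem 4.2.*

## 7. AN EXAMPLE

We end by showing that the finite set in Theorem 2.3 is not empty. Table 2 of [GG03] contains the curve
$$C_{645}:\ y^2=x^6+8x^4+20x^2+12x+4,$$
attached to a newform $f$ of level $645=3\cdot5\cdot43$ with trivial Nebentypus. It therefore has a parametrization $\pi:X_0(645)\to C_{645}$, and the prime 2 is good.

Let $p$ divide 645. Suppose that some element of $K$ did not normalize the Iwahori subgroup at $p$. Then $K$ would contain two distinct Iwahori subgroups, and hence a conjugate of $GL_2(\mathbb Z_p)$. This is impossible, because $K$ fixes $f$ and $f$ is new at $p$.

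So $\Gamma_\pi$ lies in the group $\Gamma_0^*(645)$ generated by $\Gamma_0(645)$ and the Atkin–Lehner involutions. The curve $X_0^*(645)$ has genus 5 (see [BG21]). Thus $\Gamma_\pi\backslash\mathfrak H^*$ has genus at least 5, and $\pi$ is exceptional.
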